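\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\supp}{supp}

\title{More than $2^d$ touching simplices via subcube profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two $d$-simplices in $\R^d$ touch if their intersection has dimension $d-1$.
Let $f(d)$ denote the largest number of $d$-simplices that touch pairwise.
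We show that $f(4)\geq17$ and that for all $d\geq5$,
\[
f(d)\geq\tfrac98\cdot2^d.
\]
This disproves the conjecture $f(d)=2^d$, which goes back to Bagemihl
[Amer. Math. Monthly \textbf{63} (1956), 328--329], in every dimension
$d\geq4$. The proof records each simplex by a subcube of a hypercube and
relaxes touching to a condition on these subcubes. We show that the relaxation
is asymptotically exact and that $f(d)/2^d$ tends to a limit smaller than $2$,
which improves the upper bound of Perles by a constant factor.
\end{abstract}

\maketitle

\section{Introduction}

A classical question of combinatorial geometry asks how many convex bodies of a
given kind can all border on one another. Two convex $d$-polytopes in $\R^d$
\emph{touch} if their intersection is $(d-1)$-dimensional, and a family is
\emph{neighbourly} if every two of its members touch. In the plane such a
family has at most four members, since $K_5$ is not planar. In $\R^3$ it can be
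arbitrarily large (see Besicovitch~\cite{Bes}), so one has to restrict the
shape of the members.

The best known case is that of simplices, the subject of a chapter of
\emph{Proofs from THE BOOK}~\cite{AZ}. Let $f(d)$ be the maximum size of a
neighbourly family of $d$-simplices in $\R^d$. This paper concerns the
following conjecture, which goes back to a 1956 note of Bagemihl~\cite{Bag}.

\begin{conjecture}\label{conj}
For every $d\geq1$ we have $f(d)=2^d$.
\end{conjecture}

The cases $d=1,2$ are easy. For $d=3$, Bagemihl found eight neighbourly
tetrahedra, Baston~\cite{Bas} showed that ten are impossible, and
Zaks~\cite{Zak91} excluded nine with the help of a computer. In general,
Zaks~\cite{Zak81} and Perles~\cite{Per} proved, respectively, the lower and
upper bounds
\begin{equation}\label{old}
2^d\leq f(d)\leq2^{d+1}.
\end{equation}
We show that the conjecture fails in all the remaining dimensions.

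\begin{theorem}\label{main}
We have $f(4)\geq17$, and $f(d)\geq9\cdot2^{d-3}$ for every $d\geq5$.
\end{theorem}

Thus Conjecture~\ref{conj} holds if and only if $d\leq3$. We also prove that
the upper bound in \eqref{old} is not asymptotically correct.

\begin{theorem}\label{limit}
The limit $\lambda=\lim_{d\to\infty}f(d)/2^d$ exists and satisfies
$\frac98\leq\lambda<2$. Moreover $f(d)\leq\lambda2^d$ for every $d$.
\end{theorem}

We know of no earlier improvement of the lower bound in \eqref{old}. The
improvements of the upper bound known to us are additive: Kisielewicz and
Przes\l awski~\cite{KP} obtained $2^{d+1}-2$, and Kisielewicz~\cite{Kis} showed
that $2^{d+1}-f(d)\to\infty$.

Our approach has parallels with the work of Jenssen and Skokan~\cite{JS} on Ramsey
numbers of odd cycles. They label each vertex by a string in $\{0,1,*\}^k$,
read the string as a subcube, and replace their problem by an extremal problem
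about subcubes with a quadratic constraint. That problem turns out to have
solutions which the classical doubling construction misses. For simplices such
strings already appear in the upper bounds of Baston and Perles. We too
treat the relaxed problem as equivalent to the
original one, and search it for solutions that do not come from doubling.
We find such a solution with nine members in dimension three. Its members do
not all touch, but the missing contacts can be made in one further dimension.
An extension of Zaks's doubling argument then gives Theorem~\ref{main}. All the
calculations can be checked by hand.

\section{Notation and Terminology}

We write $[k]=\{1,\ldots,k\}$ and identify the signs $+,-$ with $1,-1$.
Simplices are closed. For $1\leq p\leq d$, a \emph{$p$-transversal} of a family
of $d$-simplices in $\R^d$ is a $p$-dimensional affine subspace that meets the
interior of every member.

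An \emph{arrangement} in $\R^d$ is a sequence $h=(h_1,\ldots,h_k)$ of
non-constant affine functions. Two of them may have the same zero set. For
$c\in\R^k$ we write $h+c=(h_1+c_1,\ldots,h_k+c_k)$. We use the following
standard description of a simplex by barycentric coordinates.

\begin{fact}\label{simplex}
Let $g_0,\ldots,g_d$ be affine functions on $\R^d$. The set
$\{x: g_i(x)\geq0\text{ for all }i\}$ is a $d$-simplex if and only if the $g_i$
are linearly independent and $\sum_i\alpha_ig_i=1$ for some positive numbers
$\alpha_i$. In that case, changing the signs of some of the $g_i$ never gives
another $d$-simplex.
\end{fact}

\section{Profiles, Separated Families and a Limit Theorem}

In this section we define the relaxed problem, state our results about it, and
outline the rest of the paper.

\subsection{Profiles}
A \emph{profile} is a string $\tau\in\{+,-,*\}^k$, and
$\supp\tau=\{i:\tau_i\neq*\}$. A profile determines a subcube and, given an
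arrangement $h$, a polyhedron:
\begin{align*}
Q(\tau)&=\{\omega\in\{+,-\}^k:\omega_i=\tau_i\text{ for all }i\in\supp\tau\},\\
P_h(\tau)&=\{x\in\R^d:\tau_ih_i(x)\geq0\text{ for all }i\in\supp\tau\}.
\end{align*}
Profiles $\sigma,\tau$ \emph{clash} at $i$ if $\{\sigma_i,\tau_i\}=\{+,-\}$.

\begin{definition}
A \emph{separated family} in $\R^d$ consists of an arrangement $h$ and a set
$\cC$ of profiles such that
\begin{enumerate}[(S1)]
\item for each $\tau\in\cC$, $|\supp\tau|=d+1$ and $P_h(\tau)$ is a
$d$-simplex;
\item any two distinct profiles in $\cC$ clash at exactly one index.
\end{enumerate}
Its \emph{members} are the simplices $P_h(\tau)$. We let $s(d)$ be the maximum
size of a separated family in $\R^d$.
\end{definition}

The subcubes $Q(\tau)$ of a separated family are disjoint, so
$s(d)\leq2^{d+1}$. This is Perles's argument.

Suppose that $\sigma$ and $\tau$ clash only at $j$. A \emph{witness} for them
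in an arrangement $h$ is a point at which $h_j=0$ and all the other
inequalities defining $P_h(\sigma)$ and $P_h(\tau)$ hold strictly. Here the two
polyhedra need not be simplices.

\begin{lemma}\label{basic}
Two members of a separated family touch if and only if their profiles have a
witness. Every neighbourly family of $d$-simplices is the set of members of a
separated family, so $f(d)\leq s(d)$.
\end{lemma}

\begin{proof}
If two members clash at $j$, their intersection lies in the hyperplane $h_j=0$.
The witnesses are exactly the common relative interior points of their two
facets in this hyperplane. This proves the first statement.

For the second, take one function for each hyperplane that contains a facet of
some member. Touching simplices have disjoint interiors, so some hyperplane
weakly separates them. It contains their intersection, and hence a facet of
each, which gives a clash. A second clash would place the intersection in two
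distinct hyperplanes, which is impossible.
\end{proof}

\subsection{The Relaxed Problem}
Although the members of a separated family need not touch, nothing is lost
asymptotically.

\begin{theorem}\label{exact}
We have $\displaystyle\lim_{d\to\infty}f(d)/2^d=\sup_{d\geq1}s(d)/2^d$.
\end{theorem}

Call a separated family in $\R^{d+1}$ \emph{based} if there is an index at
which every profile has the entry $+$. We fix such an index. Every member has a
facet in the corresponding hyperplane, and these facets form the \emph{base} of
the family. We regard the base as a family of $d$-simplices in $\R^d$.

\begin{proposition}\label{nine}
There is a based neighbourly family $\cN$ of nine simplices in $\R^4$ whose
base has a $2$-transversal.
\end{proposition}

\begin{proposition}\label{upper}
We have $\limsup_{d\to\infty}s(d)/2^d<2$.
\end{proposition}

\subsection{Proof of Theorems~\ref{main} and~\ref{limit}: An Overview}
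Zaks passes from dimension $d$ to dimension $d+1$ by erecting pyramids over two
copies of a family, one on each side of a hyperplane. A transversal line allows
him to make the two bases cross completely. We change this in two ways. First,
the pyramids on one side need not share an apex, so simplices that do not touch
in the base can touch higher up. Second, transversals of any dimension will do,
provided that the two dimensions add up to at most $d$.

Proposition~\ref{nine} is proved in Section~\ref{sec:nine}.
Section~\ref{sec:double} develops the doubling argument and proves
Theorem~\ref{exact}. In Section~\ref{sec:quad} we express (S2) as a quadratic
identity and deduce Proposition~\ref{upper}. The final section assembles these
results.

\section{Nine Simplices on a Common Base}\label{sec:nine}

In this section we prove Proposition~\ref{nine}. We construct nine pairwise
touching cones and cut them all with one hyperplane. Use coordinates
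$(x,y,z,t)$ on $\R^4$. Let $h_1=x$, $h_2=y$, $h_3=z$, $h_4=t$ and
\begin{align*}
h_5&=4x-y+z+t-11, & h_9&=x-y+2t+1,\\
h_6&=-2x+y-3t+36, & h_{10}&=3x+2y+z+10t+6,\\
h_7&=-2x+z-t+1,   & h_{11}&=10x+6y+3z+19t+20,\\
h_8&=x+y+z+t+3.
\end{align*}
Write $\ell_i$ for the linear part of $h_i$. Let $P_a=P_h(\tau^a)$ for the
following nine profiles.
\[
\begin{array}{c|ccccccccccc}
 &1&2&3&4&5&6&7&8&9&10&11\\ \hline
\tau^1&+&*&*&+&+&+&*&*&*&*&*\\
\tau^2&*&+&*&+&+&-&*&*&*&*&*\\
\tau^3&+&*&*&+&-&*&+&*&*&*&*\\
\tau^4&*&*&+&+&-&*&-&*&*&*&*\\
\tau^5&*&*&*&-&*&*&*&-&*&-&+\\
\tau^6&*&*&*&-&*&*&*&-&+&+&*\\
\tau^7&+&*&*&-&*&*&*&*&-&+&*\\
\tau^8&*&+&*&-&*&*&*&+&+&*&*\\
\tau^9&-&-&-&*&*&*&*&+&*&*&*
\end{array}
\]
The first eight form two groups of four on opposite sides of $h_4=0$, as in a
doubling. Their six entries in columns $1,2,3$ play no part in separating them
from one another. Placing these six facets in only three hyperplanes is what
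leaves room for $\tau^9$.

Columns $1,\ldots,10$ give the clashes
\[
137|9,\quad 28|9,\quad 4|9,\quad 1234|5678,\quad 12|34,\quad 1|2,\quad
3|4,\quad 89|56,\quad 68|7,\quad 67|5,
\]
and column $11$ gives none. Each of the $36$ pairs occurs exactly once, so (S2)
holds.

We shall need several sets of the $\ell_i$ to be linearly independent. Once the
coordinate functions in such a set are eliminated, each check is a minor of
order at most two or one of
\begin{equation}\label{minors}
\begin{aligned}
\det\nolimits_{yzt}(\ell_5,\ell_6,\ell_7)&=-1,&\qquad
\det\nolimits_{xyz}(\ell_7,\ell_8,\ell_{10})&=1,\\
\det\nolimits_{xyz}(\ell_8,\ell_9,\ell_{10})&=3,&
\det\nolimits_{xyz}(\ell_8,\ell_{10},\ell_{11})&=-1,
\end{aligned}
\end{equation}
where the subscript lists the columns used.

\begin{lemma}\label{cut}
Let $H=6x+3y+z+7t$. For all sufficiently large $M$, each
$S_a=P_a\cap\{H\leq M\}$ is a $4$-simplex.
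\end{lemma}

\begin{proof}
For each $a$ the four forms $\ell_i$ with $i\in\supp\tau^a$ are linearly
independent (use \eqref{minors} for $a=5,6$). Moreover $H$ is a combination of
them whose coefficients have the signs prescribed by $\tau^a$:
\begin{align*}
\tau^1:\quad H&=10\ell_1+18\ell_4+\ell_5+4\ell_6, &
\tau^6:\quad 3H&=-47\ell_4-4\ell_8+\ell_9+7\ell_{10},\\
\tau^2:\quad H&=5\ell_2+3\ell_4+\ell_5-\ell_6, &
\tau^7:\quad H&=4\ell_1-\ell_4-\ell_9+\ell_{10},\\
\tau^3:\quad H&=26\ell_1+14\ell_4-3\ell_5+4\ell_7, &
\tau^8:\quad H&=7\ell_2-4\ell_4+\ell_8+5\ell_9,\\
\tau^4:\quad H&=13\ell_3+\ell_4-3\ell_5-9\ell_7, &
\tau^9:\quad H&=-\ell_1-4\ell_2-6\ell_3+7\ell_8,\\
\tau^5:\quad H&=-\ell_4-\ell_8-\ell_{10}+\ell_{11}.
\end{align*}
So a positive combination of $M-H$ and the four functions $\tau^a_ih_i$ is a
constant, and this constant is positive for large $M$. These five functions
then span all affine functions, and Fact~\ref{simplex} applies.
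\end{proof}

\begin{lemma}\label{witness}
Every two of $\tau^1,\ldots,\tau^9$ have a witness in $h$.
\end{lemma}

\begin{proof}
Each row of the table gives a set of profiles and the values of the $h_i$ at a
point. The first four values are the coordinates of the point. A dot marks a
function that none of the listed profiles uses.
\[
\begin{array}{l|rrrr|rrrrrrr}
a&h_1&h_2&h_3&h_4&h_5&h_6&h_7&h_8&h_9&h_{10}&h_{11}\\ \hline
1,2,3,4&1&50&29&28&0&0&0&\cdot&\cdot&\cdot&\cdot\\
1,2,5,6&18&0&-60&0&1&0&\cdot&-39&19&0&20\\
1,2,7,8&37&38&1&0&100&0&\cdot&79&0&194&\cdot\\
1,2,9&0&0&0&12&1&0&\cdot&15&\cdot&\cdot&\cdot\\
3,4,5,6&1&-5&1&0&-1&\cdot&0&0&7&0&3\\
3,4,7,8&1&2&1&0&-8&\cdot&0&7&0&14&\cdot\\
3,4,9&0&0&0&1&-10&\cdot&0&4&\cdot&\cdot&\cdot\\
5,6,7,8&6&3&-10&-2&\cdot&\cdot&\cdot&0&0&0&30\\
5,6,9&-1&-1&-1&0&\cdot&\cdot&\cdot&0&1&0&1\\
7,8,9&0&0&0&-1/2&\cdot&\cdot&\cdot&5/2&0&1&\cdot
\end{array}
\]
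In each row the point lies in $P_a$ for every listed $a$. The functions shown
as $0$ have linearly independent linear parts (use \eqref{minors} for the
first, fifth and eighth rows). By moving the point slightly we can therefore
give these functions any sufficiently small values, without changing the signs
of the non-zero entries.

Any two profiles are listed together in some row. Keep the function at which
they clash equal to zero, and give each other vanishing function the sign that
either profile prescribes. There is no second clash, so the prescriptions are
consistent. The resulting point is a witness.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nine}]
Take $M$ so large that Lemma~\ref{cut} applies and $H<M$ at the $36$ witnesses.
Append the function $M-H$ to $h$ and the entry $+$ to every profile. Then
$S_1,\ldots,S_9$ form a based family $\cN$, which is neighbourly by
Lemma~\ref{basic}.

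It remains to find the transversal. Let $\varphi=4z-y$. Each vector $v$ below
satisfies $\tau^a_i\ell_i(v)\geq0$ for all $i\in\supp\tau^a\cap[11]$ and all
the listed $a$.
\[
\begin{array}{l|cc}
a&\varphi(v)>0&\varphi(v)<0\\ \hline
1,2&(0,0,1,0)&(1,2,-2,0)\\
3,4&(1,6,2,0)&(0,1,0,0)\\
5,6&(1,-2,1,0)&(1,0,-3,0)\\
7,8&(0,0,1,0)&(1,1,0,0)\\
9&(0,-1,0,1)&(0,0,-1,1)
\end{array}
\]
The ray from the apex of $P_a$ in direction $v$ stays in $P_a$, and $H(v)>0$.
For large $M$ it meets $\{H=M\}$ at a point where $\varphi$ has the sign of
$\varphi(v)$. So $\varphi$ takes both signs on each of the nine base
tetrahedra, and the plane $\{H=M,\ \varphi=0\}$ meets all their relative
interiors.
\end{proof}

\section{Doubling and a Proof of Theorem~\ref{exact}}\label{sec:double}

Throughout this section we write points of $\R^{d+1}$ as $(x,u)$ with
$x\in\R^d$. Our first lemma erects pyramids whose horizontal sections run
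through a whole ray of arrangements.

\begin{lemma}\label{pyramid}
Let $\cF$ be a separated family in $\R^d$ with arrangement
$h=(h_1,\ldots,h_k)$ and profile set $\cC$, and let $c\in\R^k$. There is a
based family in $\R^{d+1}$ with base $\cF$ and profiles $(\tau,+)$,
$\tau\in\cC$, with the following property. If $\sigma,\tau\in\cC$ have a
witness in $h+\theta c$ for some $\theta\geq0$, then the corresponding members
touch.
\end{lemma}

\begin{proof}
For small $\varepsilon>0$ take the arrangement
$(\hat h_1,\ldots,\hat h_k,u)$, where
\[
\hat h_i(x,u)=h_i(x)-uh_i(0)+\varepsilon uc_i.
\]
Let $\tau\in\cC$. By Fact~\ref{simplex} we have $\sum\alpha_i\tau_ih_i=1$ with
all $\alpha_i>0$, the sum being over $\supp\tau$. Hence
\[
\sum\alpha_i\tau_i\hat h_i+\Bigl(1-\varepsilon\sum\alpha_i\tau_ic_i\Bigr)u=1,
\]
and the coefficient of $u$ is positive for small $\varepsilon$. Restricting to
$u=0$ shows that these $d+2$ functions are linearly independent. So $(\tau,+)$
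defines a simplex, whose facet in $u=0$ is $P_h(\tau)$. Condition (S2) is
inherited.

Now let $x$ be a witness for $\sigma,\tau$ in $h+\theta c$. We may assume that
$\theta>0$, since a witness for $\theta=0$ can be moved slightly to give one
for any small $\theta$. Choose $u\in(0,1)$ with $\varepsilon u/(1-u)=\theta$.
Then
\[
\hat h_i\bigl((1-u)x,u\bigr)=(1-u)\bigl(h_i(x)+\theta c_i\bigr)
\quad\text{for all }i,
\]
so $((1-u)x,u)$ is a witness for $(\sigma,+)$ and $(\tau,+)$.
\end{proof}

Suppose that two based families have their bases in $u=0$ and lie on opposite
sides of this hyperplane. Their union is then a separated family. Its
arrangement consists of $u$ and the remaining functions of the two families,
indexed separately, so that members of different families clash only at $u$.

\begin{lemma}\label{glue}
Let $1\leq q\leq p\leq d$. Let $\cA$ and $\cB$ be based families in $\R^{d+1}$
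whose bases have a $p$-transversal and a $q$-transversal respectively. Then
there are affine copies $\cA'$ and $\cB'$, based on opposite sides of $u=0$,
such that $\cA'\cup\cB'$ has a $p$-transversal and the following hold, where
$h$ is the arrangement of $\cA'\cup\cB'$.
\begin{enumerate}[(i)]
\item If $p+q\leq d$, then every member of $\cA'$ touches every member
of $\cB'$.
\item If $p+q=d+1$, then there is a vector $c$ such that every profile of
$\cA'$ and every profile of $\cB'$ have a witness in $h+\theta c$ for some
$\theta>0$, which may depend on the pair.
\end{enumerate}
\end{lemma}

\begin{proof}
Place $\cA$ in $u\geq0$ and $\cB$ in $u\leq0$, with base simplices $A_i$ and
$B_j$ in $u=0$. We let affine maps of $\R^d$ act on $\R^{d+1}$ by fixing $u$.
Let $\pi$ be the projection of $\R^d$ onto the span of the first $p$ coordinate
vectors, and $\rho$ the projection onto the span of the last $q$. We may assume
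that these two subspaces are the given transversals.

Choose a $p$-dimensional linear subspace $L$ that is mapped by $\pi$ and $\rho$
onto their respective images. A generic $L$ will do, as $q\leq p$. Choose
$v_i,w_j\in L$ with $\pi(v_i)$ interior to $A_i$ and $\rho(w_j)$ interior to
$B_j$. For any $v\in L$ we may add $v$ to all the $v_i$ if we also translate
$\cA$ by $\pi(v)$, and similarly for $\cB$. The $p$th coordinate is not
identically zero on $L$, so we can arrange that
\begin{equation}\label{apart}
(v_i)_p>0>(w_j)_p\quad\text{for all }i,j.
\end{equation}

Obtain $\cA'$ from $\cA$ by multiplying the last $d-p$ coordinates of $\R^d$ by
a large number $R$, and $\cB'$ from $\cB$ by multiplying the first $d-q$ by
$R$. Let $A_i',B_j'$ be the new base simplices. Any fixed $x$ with
$\pi(x)=\pi(v_i)$ is interior to $A_i'$ once $R$ is large, because its preimage
tends to $\pi(v_i)$. Likewise any fixed $x$ with $\rho(x)=\rho(w_j)$ is
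interior to $B_j'$. We use this for finitely many points only, so one value of
$R$ suffices.

In particular $v_i$ is interior to $A_i'$ and $w_j$ is interior to $B_j'$. By
\eqref{apart}, the subspace $\{(x,\delta x_p):x\in L\}$ is a $p$-transversal of
$\cA'\cup\cB'$ for small $\delta>0$.

If $p+q\leq d$, then $\pi$ and $\rho$ involve disjoint sets of coordinates. For
each $i,j$ there is then an $x$ with $\pi(x)=\pi(v_i)$ and $\rho(x)=\rho(w_j)$,
and $(x,0)$ is a witness. This proves (i).

If $p+q=d+1$, they share only the $p$th coordinate. Let $e_p$ be the $p$th
coordinate vector. Given $i,j$, put $\theta=(v_i)_p-(w_j)_p>0$. There is an $x$
with $\pi(x)=\pi(v_i)$ and $\rho(x-\theta e_p)=\rho(w_j)$, and $(x,0)$ becomes
a witness when $\cB'$ is translated by $\theta e_p$. This translation fixes $u$
and adds a fixed multiple of $\theta$ to each other function of $\cB'$. It thus
replaces $h$ by $h+\theta c$, with $c$ independent of $i$ and $j$, which
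proves (ii).
\end{proof}

Let $\cF$ be a separated family with a $p$-transversal. To \emph{double $\cF$
along $c$} is to apply Lemma~\ref{pyramid}, and then apply Lemma~\ref{glue}
with $q=p$ to two copies of the result. We record the outcome.

\begin{corollary}\label{double}
Let $\cF$ be a separated family in $\R^d$ with arrangement $h$ and a
$p$-transversal. Doubling $\cF$ along $c$ gives a separated family in
$\R^{d+1}$ with a $p$-transversal. It consists of two halves, each indexed by
$\cF$, and it has the following properties.
\begin{enumerate}[(i)]
\item A pair with a witness in $h+\theta c$ for some $\theta\geq0$ gives a
touching pair in each half. In particular, touching pairs remain touching.
\item If $2p\leq d$, then any two members of different halves touch.\qed
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{exact}]
Since $f\leq s$, it suffices to show that a separated family $\cF$ in $\R^p$
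yields $f(d)\geq|\cF|2^{d-p}$ for all large $d$. The whole space is a
$p$-transversal of $\cF$. Doubling $p$ times along $0$ gives a separated family
$\cG$ in $\R^{2p}$ with a $p$-transversal. From now on
Corollary~\ref{double}(ii) applies to every doubling.

After $m$ further doublings the family consists of $2^m$ blocks, each indexed
by $\cG$, and members of different blocks touch. Each block has its own set of
\emph{private} indices, used by no other block, on which its profiles are those
of $\cG$. At every other index the profiles of a block agree with one another.

Fix two profiles $\sigma,\tau$ of $\cG$. In each block pick a point $x$
interior to the copy of $\sigma$. For the private indices $i$ of that block,
choose $c_i$ so that $h_i(x)+c_i$ is zero at the clash, and otherwise has the
sign (if any) prescribed by $\sigma$ or $\tau$. Put $c_i=0$ at all indices that
are private to no block. Then in every block the copies of $\sigma$ and $\tau$
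have a witness in $h+c$. After doubling along $c$, all copies of this pair
touch.

Treat the pairs of $\cG$ one after another. After $\binom{|\cG|}{2}$ doublings
the family is neighbourly, and it remains so under all further doublings.
\end{proof}

\section{A Quadratic Constraint and a Proof of
Proposition~\ref{upper}}\label{sec:quad}

In this section we show that the subcubes of a separated family miss a fixed
proportion of the hypercube. Fix a separated family in $\R^d$ with profile set
$\cC\subseteq\{+,-,*\}^k$, and let $n=|\cC|$. Give each point of $\{+,-\}^k$
mass $2^{d+1-k}$, and call this measure $\mu$. Then $\mu(Q(\tau))=1$ for
$\tau\in\cC$, and the set $U$ of points in none of these subcubes has
$\mu(U)=2^{d+1}-n$.

Let $m(\tau,i)$ be the number of profiles in $\cC$ that clash with $\tau$ at
$i$. Define
\[
F(\tau)=\sum_{i:\,m(\tau,i)>0}\frac1{m(\tau,i)},\qquad
r(\tau,\omega)=\sum_{\substack{i\in\supp\tau\\ \omega_i\neq\tau_i}}m(\tau,i),
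\qquad
W(\tau)=\sum_{\omega\in U}\frac{2^{d+1-k}}{(1+r(\tau,\omega))^2}.
\]
Thus $W(\tau)$ measures the uncovered mass near $Q(\tau)$. The first lemma
rests on the Graham--Pollak theorem~\cite{GP}, for which we include Tverberg's
proof~\cite{Tve}. Zaks~\cite{Zak85} earlier connected that theorem with
neighbourly families.

\begin{lemma}\label{GP}
$\sum_{\tau\in\cC}F(\tau)\geq2(n-1)$.
\end{lemma}

\begin{proof}
Let $\cC_i^+$ and $\cC_i^-$ be the sets of profiles with entry $+$ and $-$ at
$i$, and let $I$ be the set of indices for which both are non-empty. By (S2),
every $\xi\in\R^{\cC}$ satisfies
\[
\Bigl(\sum_{\tau\in\cC}\xi_\tau\Bigr)^2
-2\sum_{i\in I}\Bigl(\sum_{\sigma\in\cC_i^+}\xi_\sigma\Bigr)
\Bigl(\sum_{\tau\in\cC_i^-}\xi_\tau\Bigr)=\sum_{\tau\in\cC}\xi_\tau^2.
\]
If $|I|\leq n-2$, then some $\xi\neq0$ has sum zero on $\cC$ and on each
$\cC_i^+$ with $i\in I$, which contradicts the identity. So $|I|\geq n-1$. Each
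$i\in I$ contributes $|\cC_i^+|/|\cC_i^-|+|\cC_i^-|/|\cC_i^+|\geq2$ to
$\sum_\tau F(\tau)$.
\end{proof}

\begin{lemma}\label{share}
$\sum_{\tau\in\cC}W(\tau)\leq3(2^{d+1}-n)$.
\end{lemma}

\begin{proof}
Fix $\omega$. Direct each pair of profiles towards the one that disagrees with
$\omega$ at their clash. This is a tournament in which $\tau$ has indegree
$r(\tau,\omega)$. Any $j$ vertices include one of indegree at least $(j-1)/2$,
so the $j$th smallest value of $1+r(\tau,\omega)$ is at least $(j+1)/2$. Hence
\[
\sum_{\tau\in\cC}(1+r(\tau,\omega))^{-2}\leq4\sum_{j\geq1}(j+1)^{-2}<3.
\]
Now sum over $\omega\in U$.
\end{proof}

\begin{lemma}\label{local}
There is an absolute constant $K$ such that $F(\tau)\leq1.99+KW(\tau)$ for all
$\tau\in\cC$.
\end{lemma}

\begin{proof}
Write $W=W(\tau)$, and let $m_1\leq m_2\leq\cdots$ be the non-zero numbers
$m(\tau,i)$, listed with multiplicity. Let $Q_j$ be the subcube obtained by
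replacing the entries of $\tau$ that correspond to $m_1,\ldots,m_j$ by $*$.
Then $\mu(Q_j)=2^j$, and $r(\tau,\omega)\leq jm_j$ on $Q_j$. Any other profile
whose subcube meets $Q_j$ clashes with $\tau$ at one of these $j$ indices, so
there are at most $jm_j$ of them. It follows that
\begin{equation}\label{Wbound}
W\geq\frac{2^j-1-jm_j}{(1+jm_j)^2}.
\end{equation}

Suppose that $m_1=1$, and let $\sigma$ be the only other profile whose subcube
meets $Q_1$. By Fact~\ref{simplex}, $\supp\sigma\neq\supp\tau$. So
$Q(\sigma)\cap Q_1$ has at least $d+2$ fixed coordinates and mass at most
$1/2$. Thus $\mu(Q_1\cap U)\geq1/2$, and $W\geq1/8$ in this case.

Put $b_1=2$ and $b_j=\lceil(2^j-1)/j\rceil$ for $j\geq2$. Since
$\sum_{j\geq6}j2^{-j}=7/32$,
\[
\sum_{j\geq1}\frac1{b_j}\leq
\frac12+\frac12+\frac13+\frac14+\frac17+\frac{64}{63}\cdot\frac7{32}<1.95.
\]
Fix $J\geq25$ such that $2^j-1-j^3\geq j^2(1+j^3)^2$ for all $j>J$.

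Let $j\leq J$. If $m_j<b_j$, then either $j=1$ and $W\geq1/8$, or
$jm_j\leq2^j-2$ and \eqref{Wbound} gives $W\geq4^{-j}$. In all cases,
therefore, $1/m_j\leq1/b_j+4^JW$. Now let $j>J$. Either $m_j\geq j^2$, or
\eqref{Wbound} gives $W\geq j^2$. So $1/m_j\leq(1+W)/j^2$. Summing over $j$, we
obtain
\[
F(\tau)\leq1.95+J4^JW+\frac{1+W}{J}\leq1.99+(J4^J+1)W.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{upper}]
The three lemmas give $2(n-1)\leq1.99n+3K(2^{d+1}-n)$. Hence
\[
s(d)\leq\frac{3K\cdot2^{d+1}+2}{3K+0.01},
\]
and the proposition follows.
\end{proof}

\section{Proof of Main Theorems}

We now combine the previous sections. For $d=4$ we also need Zaks's
construction in the following form (see also~\cite{AZ}).

\begin{theorem}[Zaks~\cite{Zak81}]\label{zaks}
For every $d\geq2$ there is a neighbourly family of $2^d$ simplices in $\R^d$
with a $1$-transversal.
\end{theorem}

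\begin{proof}[Proof of Theorem~\ref{main}]
Let $\cN$ be as in Proposition~\ref{nine}. Apply Lemma~\ref{pyramid} with $c=0$
to the eight tetrahedra of Theorem~\ref{zaks}. This gives a based neighbourly
family $\cB$ of eight simplices in $\R^4$ whose base has a $1$-transversal.
Apply Lemma~\ref{glue}(i) to $\cN$ and $\cB$ with $(d,p,q)=(3,2,1)$. The result
is a neighbourly family of $9+8=17$ simplices in $\R^4$.

Next apply Lemma~\ref{glue}(ii) to two copies of $\cN$ with $(d,p,q)=(3,2,2)$.
We obtain a separated family of $18$ simplices in $\R^4$ with a $2$-transversal
and arrangement $h$, together with a vector $c$. Every pair has a witness in
$h+\theta c$ for some $\theta\geq0$, where we take $\theta=0$ for pairs within
one copy. By Corollary~\ref{double}, doubling along $c$ gives a neighbourly
family of $36$ simplices in $\R^5$ with a $2$-transversal. Doubling repeatedly
along $0$ now gives $f(d)\geq36\cdot2^{d-5}=9\cdot2^{d-3}$ for all $d\geq5$.
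\end{proof}

\begin{proof}[Proof of Theorem~\ref{limit}]
By Theorem~\ref{exact} the limit $\lambda$ exists, and
$f(d)\leq s(d)\leq\lambda2^d$ for all $d$. Theorem~\ref{main} gives
$\lambda\geq9/8$, and Proposition~\ref{upper} gives $\lambda<2$.
\end{proof}

\medskip
\noindent\textbf{Concluding Remarks.}
We have not determined $f(4)$ or $\lambda$, and the gap below $2$ given by
Section~\ref{sec:quad} is very small. The base of $\cN$ is itself a separated
family, so $s(3)\geq9>f(3)$, and the relaxation need not be exact in a fixed
dimension. By Theorem~\ref{exact}, any one separated family with more than
$9\cdot2^{d-3}$ members in $\R^d$ would improve our lower bound on $\lambda$.
It would be interesting to know whether $s(3)\geq10$ or $s(4)\geq19$.

\end{document}
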